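# A Kazhdan–Lusztig Equivalence for Positive Representations of $\mathcal U_q(\mathfrak g_{\mathbb R})$ and $W$-Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a simple Lie algebra and $q=e^{\pi ib^2}$, with $b^2<\frac12$ irrational. We construct the conformal net of the principal $W$-algebra of $\mathfrak g$ at coupling $b$. We prove that its principal series representations, under Connes fusion, generate a braided tensor category equivalent to that of the positive representations of $\mathcal U_q(\mathfrak g_{\mathbb R})$. The representation $\mathcal P_\lambda$ corresponds to the Fock module of momentum $\lambda$, and the universal $R$-matrix corresponds to the braiding. The main tool is a continuum limit of the factorization of the $R$-matrix into quantum dilogarithms.

**Keywords.** Positive representations, $W$-algebras, conformal nets, screening operators, $R$-matrix

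## 1 Introduction

Kazhdan and Lusztig [KL] identified the fusion of modules over an affine Lie algebra with the tensor product of modules over a quantum group. When Frenkel and Ip introduced the *positive representations* $\mathcal P_\lambda$ of split real quantum groups, they proposed a continuous analogue in which the affine Lie algebra is replaced by a $W$-algebra [FI]. Goncharov and Shen conjectured such a correspondence in terms of conformal blocks [GS]. For $\mathfrak{sl}_2$ the picture goes back to Ponsot and Teschner [PT], and Teschner [T1, T2] suggested that the right tensor product is Connes fusion, as in Wassermann's work on loop groups [Wa]. We prove the equivalence in this last form, in arbitrary rank.

### 1.1 Positive representations and $W$-algebras

Let $\mathfrak h$ be the Euclidean space spanned by the roots of $\mathfrak g$, and put $\varrho=b\rho+b^{-1}\rho^\vee$. The $W$-algebra $W_b(\mathfrak g)$ is the joint kernel of the screening operators $\oint e^{b(\alpha_i,\varphi)}$ in the Heisenberg vertex algebra of an $\mathfrak h$-valued free field $\varphi$ [FF]. Its central charge is $\operatorname{rank}\mathfrak g+12|\varrho|^2$. Its *principal series* consists of the Fock modules $\mathcal F_\lambda$, $\lambda\in\mathfrak h$, of lowest weight $\frac12(|\lambda|^2+|\varrho|^2)$. Throughout the paper,
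$$0<b^2<\tfrac12,\qquad b^2\notin\mathbb Q .$$

Our **first main result** (Theorem 5.3 and Proposition 5.5) is that the currents of $W_b(\mathfrak g)$ generate a conformal net $\mathcal W$, equal to the commutant of self-adjoint screening operators. The representations of $\mathcal W$ form a braided tensor category $\operatorname{Rep}\mathcal W$ under Connes fusion $\boxtimes$.

Let $\mathbf{Pos}$ be the category of tensor products of positive representations and their direct integrals, with bounded intertwiners. Our **second main result** (Theorems 6.4 and 7.1) is the following.

**Theorem 1.1.** *There is a fully faithful unitary tensor functor $\Pi:\mathbf{Pos}\to\operatorname{Rep}\mathcal W$ with $\Pi(\mathcal P_\lambda)\simeq\mathcal F_\lambda$, which sends the universal $R$-matrix, followed by the flip, to the braiding. In particular*
$$\operatorname{Hom}_{\mathcal W}\big(\mathcal F_{\lambda_1}\boxtimes\dots\boxtimes\mathcal F_{\lambda_n},\ \mathcal F_{\mu_1}\boxtimes\dots\boxtimes\mathcal F_{\mu_m}\big)\simeq\operatorname{Hom}_{\mathcal U_q(\mathfrak g_{\mathbb R})}\big(\mathcal P_{\lambda_1}\otimes\dots\otimes\mathcal P_{\lambda_n},\ \mathcal P_{\mu_1}\otimes\dots\otimes\mathcal P_{\mu_m}\big).$$

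Together with the work of Schrader and Shapiro, this gives the fusion rules of the principal series of $W_n$ (Corollary 7.2).

### 1.2 From the $R$-matrix to fusion

In the cluster realization [Ip], the generators $f_i$ are sums of $q$-commuting variables $x_k$, and the reduced $R$-matrix is an ordered product of quantum dilogarithms $g(e_{i_k}\otimes x_k)$. A Riemann sum for a screening charge is also a sum of such variables. We show that these sums converge, and that their limit is again a finite sum, indexed by a reduced word of $w_0$. The $R$-matrix then moves a positive representation across an interval of the circle, and it commutes with the $W$-algebra of that interval. This produces the functor $\Pi$. To identify $\Pi(\mathcal P_\lambda)$, we reconstruct a free field on it.

### 1.3 Relation to earlier work

Several ideas come from elsewhere. Screening charges generate a quantum nilpotent algebra [FF], and their path-ordered exponential is an $R$-matrix [BLZ]. Teschner [T1] proposed treating the charge of $\mathfrak{sl}_2$ as a positive operator with complex powers, and [CPT] discusses a conjectural extension to $\mathfrak{sl}_3$. Our use of a half-braiding is modeled on Jones's work on fusion spin chains [Jo]. The embedding of the Virasoro net into the current net on the line is due to Buchholz and Schulz-Mirbach [BS]. The $W_3$ nets were constructed in [CTW], and unitarity of principal $W$-algebras is studied in [KMP].

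We do not treat $b^2\ge\frac12$. Nor do we compare Connes fusion with the algebraic coinvariants of [GS], so their conjecture on surfaces of arbitrary genus is not proved here.

### 1.4 Outline of the paper

Section 2 studies sums of $q$-commuting positive operators. Section 3 recalls the positive representations and constructs the transport operators. Sections 4 and 5 construct the screening operators and the net $\mathcal W$. Section 6 defines the functor, and Section 7 identifies its image. The quantum dilogarithm identities are collected in Appendix A.

## 2 Feigin chains

### 2.1 Notations

Long roots have squared length $2$. We put $b_i^2=\frac12b^2(\alpha_i,\alpha_i)$, $g_i=g_{b_i}$ and $N=l(w_0)$. A *positive* operator is self-adjoint, nonnegative and injective. Sums are form sums. If the imaginary powers of $x$ and $y$ commute up to phases, then $xy$ and $x/y$ mean $\exp(\log x\pm\log y)$. We write $\langle\cdots\rangle$ for a generated von Neumann algebra.

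A Hilbert space is *graded* if it carries an $\mathfrak h$-valued tuple $H$ of commuting self-adjoint operators. An operator $x$ has *degree* $\alpha$ if $e^{i(v,H)}xe^{-i(v,H)}=e^{b(v,\alpha)}x$ for all $v\in\mathfrak h$. We put $K_i=e^{\pi b(\alpha_i,H)}$, and $KX=(K_iX_i)_i$ for a tuple $X=(X_i)$.

**Definition 2.1.** Let $x,y$ be positive operators with assigned colors $i,j$. We say that $x$ *precedes* $y$, and write $x<y$, if
$$x^{is}y^{it}=e^{-\pi ib^2(\alpha_i,\alpha_j)st}\,y^{it}x^{is}\qquad(s,t\in\mathbb R).$$
A *chain* with word $(i_1,\dots,i_m)$ is a sequence $x=(x_1,\dots,x_m)$ with these colors such that $x_k<x_l$ for $k<l$. It is *graded* if $x_k$ has degree $\alpha_{i_k}$. Put
$$f_i(x)=\sum_{i_k=i}x_k .$$
A *block* is a tuple $f(x)=(f_i(x))_i$ whose word is a reduced word of $w_0$.

Thus $f(x)$ is Feigin's homomorphism. A unitary is *neutral* if it is a product of functions of monomials in the $x_k$ of total weight zero. It then commutes with every operator that precedes, or follows, all the variables involved.

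### 2.2 Coordinates of a block

We use the change-of-word transformations of [Ip2, Ip3]. They act separately on the two halves of a positive representation [Ip, §7], and on one half they read as follows.

**Lemma 2.2** (Ip). *Let the word of $x$ be one side of a braid relation. There are a neutral unitary $U\in\langle x\rangle$ and a chain $x'$ of monomials in $x$, of the appropriate weights, whose word is the other side, such that $f(x)=Uf(x')U^*$.*

By (A.2), two adjacent variables of the same color can also be merged by a neutral unitary. Tits' solution of the word problem gives the next statement.

**Lemma 2.3.** *For every chain $x$ and every reduced word of the Demazure product of its word, there is a chain $\hat x$ with that word, affiliated with $\langle x\rangle$, such that $f(\hat x)=f(x)$. It is graded if $x$ is, and it precedes or follows whatever $x$ does.*

**Lemma 2.4.** *If the word of $x$ is reduced, then $x$ is determined by its word and by $f(x)$, and $\langle x\rangle=\langle f(x)\rangle$.*

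*Proof.* Let $\mathcal O$ be the subalgebra of the quantum torus generated by the $f_i$. It contains a monomial $\Delta$ divisible by the last variable $x_m$, namely the image of an extremal matrix coefficient [Be]. The $q$-derivative in $x_m$ is a twisted derivation that sends each $f_i$ to a scalar, so it preserves $\mathcal O$. Since $q$ is not a root of unity, $\Delta/x_m\in\mathcal O$.

Let $M=P(f)$ be either of these two monomials, normalized to be positive. Let $\mathcal D$ be the common domain of all words in the $f_i$. Let $\mathcal D_0\subset\mathcal D$ be the common domain of all Laurent monomials, which is a core for each of them. For $\xi\in\mathcal D$ and $\eta\in\mathcal D_0$ we have $\langle P(f)\xi,\eta\rangle=\langle\xi,M\eta\rangle$. Hence $M$ is the closure of $P(f)|_{\mathcal D}$, so it is determined by $f$ and affiliated with $\langle f\rangle$. The same follows for $x_m$.

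By (A.2), multiplying $g_{i_m}(tf_{i_m}(x))$ on the right by $g_{i_m}(tx_m)^*$ removes $x_m$ from the sum. We conclude by induction on $m$. ∎

A block therefore has canonical *coordinates* for each reduced word of $w_0$. They are equivariant under unitary conjugation and under rescaling of the $f_i$. In particular, if two blocks satisfy $X<Y$ componentwise, so do their coordinates, and $X+Y$ is a block.

We write $\ell_i$ for the first coordinate in a word beginning with $i$, and $r_i$ for the last coordinate in a word ending with $i$. The choice of word is immaterial, since two such words are related by braid moves that leave that letter alone.

**Lemma 2.5.** *Let $x^n$ be chains on $\mathcal H$, each a concatenation of $N$ chains $x^{n,1},\dots,x^{n,N}$. Suppose that $f_i(x^{n,a})\to Q_i^a$ and $f_i(x^n)\to Q_i$ in the strong resolvent sense, with every $Q_i^a$ injective. Then $Q$ is a block.*

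*Proof.* By Lemma 2.3 and passage to a subsequence, we may assume that the words do not depend on $n$. On a Hilbert space ultrapower of $\mathcal H$, the ultraproducts of the functional calculi of the $x_k^n$ define spectral measures $E_k$ on $[0,\infty]$.

If $F,G$ are smooth with compactly supported derivatives, the Weyl relations give
$$\|[F(R^{-1}\log x_k^n),\,G(\log x_l^n)]\|=O(1/R)$$
uniformly in $n$. Hence $E_k(\{0\})$ and $E_k(\{\infty\})$ commute with every $E_l$. The ultrapower thus splits into finitely many pieces, on each of which every $x_k$ is zero, infinite or positive. The positive ones form a chain.

We have $(1+\epsilon x_k^n)^{-1}\ge(1+\epsilon f_{i_k}(x^n))^{-1}$. So $\mathcal H$ is orthogonal to the pieces with an infinite variable. On the other pieces, (A.2) identifies the ultraproduct of $g_i(tf_i(x^{n,a}))$ with $g_i(tf_i(x^a))$, where $x^a$ is the limit chain. Thus $\mathcal H$ reduces $f_i(x^a)$, and the restriction is $Q_i^a$.

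By injectivity, $\mathcal H$ lies in the sum of the pieces on which each $x^a$ contains all colors. There the total word contains a reduced word of $w_0$ as a subword, so $f(x)$ is a block. By Lemma 2.4, $\mathcal H$ reduces its coordinates. ∎

## 3 Positive representations and transport operators

### 3.1 Positive representations

We recall the realization in [Ip, §4], after an invertible linear change of the parameter $\lambda$.

On $L^2(\mathbb R^N)$ there is a chain with word $(i_N,\dots,i_1,i_1,\dots,i_N)$, whose logarithms form a basis of the linear forms in position and momentum. Its two halves define blocks $f^{L}<f^{R}$, which generate all bounded operators. A unique linear combination $H^0$ of these logarithms makes the chain graded. Its components commute, so $H^0$ has total weight zero. The representation $\mathcal P_\lambda$ is
$$H=H^0-\lambda,\qquad f_i=f_i^L+f_i^R,\qquad e_i=K_i/r_i(f^R)+K_i^{-1}/\ell_i(f^L).\tag{3.1}$$
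One has $\mathcal P_\lambda\simeq\mathcal P_{w\lambda}$ for every $w$ in the Weyl group [Ip2, Ip3].

We also allow $\lambda$ to be a commuting self-adjoint tuple on a separable multiplicity space, which gives direct integrals. The objects of $\mathbf{Pos}$ are the finite tensor products of these, for the coproduct
$$\Delta(e_i)=e_i\otimes K_i+1\otimes e_i,\qquad\Delta(f_i)=K_i^{-1}\otimes f_i+f_i\otimes1,\qquad\Delta(H)=H\otimes1+1\otimes H .$$
Morphisms are bounded intertwiners of the self-adjoint operators $e_i,f_i,K_i$. On every object except the unit, $f$ is a graded block. Superscripts $(1),(2)$ will denote tensor legs.

### 3.2 Absorbing a chain into a block

Let $L$ be a block and $y$ a chain with word $(i_k)$. For $L<y$ and for $y<L$ respectively, define neutral unitaries, with $k$ increasing from left to right:
$$\Phi(L,y)=\prod_kg_{i_k}\big(y_k/r_{i_k}(L)\big),\qquad\Psi(y,L)=\prod_kg_{i_k}\big(y_k/\ell_{i_k}(L)\big).$$

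**Proposition 3.1.** *We have $\Phi L\Phi^*=L+f(y)$ and $\Psi(f(y)+L)\Psi^*=L$. If $L$ and $y$ are graded, then $\Phi$ and $\Psi$ depend only on $L$ and $f(y)$.*

*Proof.* Each factor of $\Phi$ replaces $r_i$ by $r_i+y_k$, by (A.2). It commutes with the other coordinates of $L$ in a word ending with $i$, and with the later $y_l$. This proves the first formula, and the second is symmetric.

Suppose that $f(y)=f(y')$. Tensor with a space carrying a block $X$, and put $L_0=K^{-1}X$, which precedes $L$, $y$ and $y'$. The unitary $D=\Phi(L,y)^*\Phi(L,y')$ commutes with $L_0$ and $L$. By Lemma 2.4 it commutes with the operator $H^0$ formed from the coordinates of $L_0<L$.

Conjugation by $e^{i(v,H^0)}$ fixes $y$ and $y'$, because $H^0$ has weight zero, and it multiplies $r_i$ by $e^{b(v,\alpha_i)}$. As all $(v,\alpha_i)\to\infty$, both factors of $D$ tend strongly to $1$. Hence $D=1$. The proof for $\Psi$ is symmetric. ∎

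We may therefore write $\Phi(L,X)$ and $\Psi(X,L)$ for a graded block $X$. Both are multiplicative in $X$. For instance, $\Phi(L,X+Y)=\Phi(L,X)\Phi(L,Y)$ when $L<X<Y$.

### 3.3 Transport operators and the $R$-matrix

Let $V\in\mathbf{Pos}$, and let $x$ be a graded chain on another space, with $X=f(x)$. Put
$$S_V[X]=\prod_kg_{i_k}(e_{i_k}\otimes x_k).$$
Below, $K$ and $f$ act on $V$, so that $K^{-1}X<f<KX$.

**Proposition 3.2.** *The unitary $S_V[X]$ depends only on $X$, and $S_V[X+Y]=S_V[X]S_V[Y]$ for $X<Y$. Moreover,*
$$S_V[X]\,(K^{-1}X+f)\,S_V[X]^*=f+KX,\tag{3.2}$$
$$S_{V_1\otimes V_2}[X]=S_{V_1}[K^{(2)}X]\,S_{V_2}[X].\tag{3.3}$$
*It commutes with $K^{-1}Y$ for $Y<X$, and with $KY$ for $Y>X$.*

*Proof.* The last assertion holds factor by factor, since $e_i$ has degree $-\alpha_i$.

Let $V=\mathcal P_\lambda$. Write $e_i=e_i^R+e_i^L$ for the two terms in (3.1). Then $e_i^R<e_j^L$ for all $i,j$. Hence each factor of $S_V$ splits by (A.2), and $e^L_{i_k}\otimes x_k$ commutes with $e^R_{i_l}\otimes x_l$ for $k<l$. Collecting factors gives
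$$S_V[X]=S^R[X]\,S^L[X],\qquad S^R[X]=\Phi(f^R,KX),\quad S^L[X]=\Psi(K^{-1}X,f^L).\tag{3.4}$$
The same computation shows that $S^L[X]$ commutes with $S^R[Y]$ for $X<Y$. Proposition 3.1 now gives all the claims for $\mathcal P_\lambda$.

Applying the same rearrangement to the two terms of $\Delta(e_i)$ gives (3.3). The claims for tensor products follow by induction. ∎

The universal $R$-matrix on $V_1\otimes V_2$, in the factorized form of [Ip, §9.4], is
$$\mathcal R=e^{-\pi i(H^{(1)},H^{(2)})}\,S_{V_1}[f^{(2)}].\tag{3.5}$$

## 4 Screening operators

### 4.1 The free field

On $\mathcal H=\int^\oplus_{\mathfrak h}\mathcal F_p\,dp$, graded by the momentum $\mathbf p$, let
$$\varphi(x)=\mathbf q+\mathbf px+\sum_{n\ne0}\frac in\,a_ne^{-inx},\qquad J=\varphi' .$$
We normalize it by $[(\mu,\varphi(x)),(\nu,\varphi(x'))]=\pi i(\mu,\nu)\operatorname{sgn}(x'-x)$ for $|x-x'|<2\pi$. Intervals are open subintervals of $\mathbb R$ of length less than $2\pi$. Any intervals appearing together are assumed to lie in a common one.

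Let $\mathcal A(I)$ and $\mathcal M(I)$ be generated by the $e^{i\varphi(h)}$ and the $e^{iJ(h)}$ respectively, for $h\in C_c^\infty(I,\mathfrak h)$. Put $\theta_v=\operatorname{Ad}e^{i(v,\mathbf p)}$, so that $\theta_v(\varphi)=\varphi+v$. Then $\mathcal A(I)$ is a crossed product of $\mathcal M(I)$ with dual action $\theta$, and so $\mathcal M(I)=\mathcal A(I)^\theta$.

The commutation relations have three consequences.

- $\operatorname{Ad}e^{iJ(h)}$ is the shift $\varphi\mapsto\varphi+2\pi h$.
- If $\chi$ is a probability density supported to the left (right) of $I$, then $\operatorname{Ad}e^{i\varphi(\mu\chi)}$ acts on $\mathcal A(I)$ as $\theta_{-\pi\mu}$ (as $\theta_{\pi\mu}$).
- $\mathcal M(I)$ commutes with $\mathcal A(D)$ for $D$ disjoint from $I$.

The factors $\mathcal M(I)$ form the current net on $S^1=\mathbb R/2\pi\mathbb Z$. We use its standard properties [BMT, BS]: Haag duality, strong additivity and the Bisognano–Wichmann property. Its irreducible locally normal representations are the $\mathcal F_p$ [BMT, We].

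A diffeomorphism $\gamma$ acts by the spatial automorphism
$$\beta_\gamma:\ \varphi(x)\mapsto\varphi(\gamma x)+\varrho\log\gamma'(x).$$
It is generated by the stress tensor of $W_b(\mathfrak g)$. If $\gamma$ is supported in $I$, it is implemented by a unitary in $\mathcal M(I)$.

We call $(-\pi,\pi)$ *the line*, with coordinate $y=\tan(x/2)$. A *line interval* is one relatively compact in it. Define $\varphi^\infty$ by $\varphi(x)=\varphi^\infty(y(x))+\varrho\log y'(x)$. Let $\pi_\infty$ be the representation of the line algebras $\mathcal M(I)$ on $\mathcal F_0$ in which $\partial_y\varphi^\infty$ is the vacuum current. Let $\Omega$ be the vacuum vector and $\omega$ the corresponding state. It is faithful on each $\mathcal M(I)$, and invariant under $\beta_\gamma$ for affine maps of $y$.

**Lemma 4.1.** *If intervals $I_n$ shrink to a point, then $\bigcap_n\mathcal A(I_n)=\mathbb C$.*

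*Proof.* An element of the intersection commutes with $e^{iJ(h)}$ for every periodic $h$ vanishing near that point. Such functions are dense in $H^{1/2}(S^1)$, so it commutes with all $e^{iJ(h)}$. Taking $h$ constant shows that it lies in $\mathcal M(I_1)$, and hence in the center of this factor. ∎

### 4.2 Convergence of Riemann sums

For a smooth probability density $\chi$, put
$$V_i(\chi)=\exp\Big(b\varphi(\alpha_i\chi)+b_i^2\iint\chi(x)\chi(x')\log|x-x'|\Big).$$
Such operators with disjoint, ordered supports form a graded chain.

**Definition 4.2.** An *approximation* of a bounded function $w\ge0$ on $I$ is a sequence of finite sums $u^n=\sum_km_kV_i(\chi_k)$, with $m_k>0$. We require that the $\chi_k$ be supported in disjoint subintervals whose maximal length tends to $0$, and that the functions $\sum_k m_k\chi_k$ be uniformly bounded and converge weak\* to $w$.

**Theorem 4.3.** *All approximations of the function $1$ on $I$ converge in the strong resolvent sense to the same positive operator $Q_i(I)$, affiliated with $\mathcal A(I)$. The tuple $Q(I)$ is a graded block, and $\beta_\gamma(Q(I))=Q(\gamma I)$. If $I$ is split at a point into $I_1<I_2$, then*
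$$Q(I_1)<Q(I_2),\qquad Q(I)=Q(I_1)+Q(I_2).$$

*Proof.* Write $g=g_i$. Let $\Omega_0\in\mathcal H$ be the Fock vacuum times a Gaussian in $\mathbf p$.

*Second moments.* We have $\langle V_i(\chi)\Omega_0,V_i(\chi')\Omega_0\rangle=\exp\iint\chi\chi'\,G$. Here $G$ is continuous off the diagonal, and $G+2b_i^2\log|x-x'|$ is bounded. By Jensen's inequality, the modulus of this inner product is at most $C\iint\chi\chi'|x-x'|^{-2b_i^2}$.

Let $u,u'$ be terms of two approximations of the same $w$. Let $u_D,u_D'$ be their parts supported in a fixed subinterval $D$. The bound just proved controls a neighborhood of the diagonal, and weak\* convergence controls its complement. Hence, as the meshes tend to zero,
$$\|u_D\Omega_0\|^2\le C|D|^{2-2b^2},\qquad\|(u_D-u_D')\Omega_0\|\to0.\tag{4.1}$$

*The basic estimate.* Suppose that $u=\sum u_k$ and $u'=\sum u'_k$, with $u_k,u_k'$ supported in consecutive intervals $D_k$. Put $\eta_k=g(\sum_{l>k}u_l)\Omega_0$, and define $\eta_k'$ likewise. By (A.2),
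$$\langle g(u)\Omega_0,g(u')\Omega_0\rangle-1=\sum_k\Big(\langle g(u_k)\eta_k,g(u_k')\eta_k'\rangle-\langle\eta_k,\eta_k'\rangle\Big).$$
Expand $g$ by (A.1). Since $\kappa$ is imaginary, the $k$-th term equals $\kappa\langle\eta_k,(u_k'-u_k)\eta_k'\rangle$, up to an error quadratic in the norms of $u_k$ and $u_k'$ applied to $\eta_k$ and $\eta_k'$. By (A.3), we may replace $\eta_k,\eta'_k$ by $\Omega_0$ in these norms. Therefore
$$\|(g(u)-g(u'))\Omega_0\|^2\le C\sum_k\Big(\|(u_k-u_k')\Omega_0\|+\|u_k\Omega_0\|^2+\|u_k'\Omega_0\|^2\Big).\tag{4.2}$$
The second formula in (A.3) gives the same estimate for the adjoints.

*Convergence.* Cut $I$ into equal intervals of length $\delta$. Apply (4.2) first to delete from each sum the terms whose supports contain a cutting point, and then to compare the two pruned sums. By (4.1), the upper limit of the left side of (4.2) is $O(\delta^{1-2b^2})$. Since $\delta$ is arbitrary and $b^2<\frac12$, this limit is zero.

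Conjugation by a Weyl operator turns approximations of $w$ into approximations of $we^{k}$, with $k$ smooth. Hence $g(tu^n)$ and its adjoint converge on all Weyl translates of $\Omega_0$, and these span $\mathcal H$. The norms of $u^n$ on such vectors are bounded, and the functions $g(t\,\cdot)$ separate the points of $[0,\infty)$. By the Stone–Weierstrass theorem, $u^n$ converges in the strong resolvent sense to a nonnegative operator. This limit does not depend on the approximation.

*Covariance.* Under $\beta_\gamma$, the mass $m_k$ is multiplied asymptotically by $(\gamma')^{b(\alpha_i,\varrho)-b_i^2}=\gamma'$. So approximations of $1$ on $I$ go to approximations of $1$ on $\gamma I$.

*Injectivity.* By covariance we may work in the line. The projection $E(I)$ onto $\ker Q_i(I)$ lies in $\mathcal M(I)$, and $E(I)\le E(D)$ for $D\subset I$. Affine invariance gives $\omega(E(I))=\omega(E(D))$, so $E(I)=E(D)$. By Lemma 4.1, $E(I)$ is a scalar. It is not $1$, because $u^n\Omega_0$ converges and $\langle\Omega_0,u^n\Omega_0\rangle$ has a positive limit.

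Degrees and the relation $<$ now pass to the limit, and additivity follows from (A.2). Finally, cut $I$ into $N$ intervals and approximate all colors with mutually disjoint supports. Lemma 2.5 shows that $Q(I)$ is a block. ∎

## 5 The conformal net of the $W$-algebra

### 5.1 The vacuum representation

**Definition 5.1.** Let $\mathcal W(I)=\mathcal M(I)\cap\langle Q(I)\rangle'$.

By Theorem 4.3, these algebras increase with $I$, are covariant under the $\beta_\gamma$, and depend only on the image of $I$ in $S^1$. The algebra $\mathcal W(I)$ contains the unitaries implementing diffeomorphisms supported in $I$. Each $\mathcal F_p$ is a representation of $\mathcal W$ by restriction.

Fix a density $\chi$ to the right of $I$, and put $\widehat Q_i=Q_i(I)/e^{b\varphi(\alpha_i\chi)}$. This operator is affiliated with $\mathcal M(D)$ for a larger interval $D$. It is conjugate to $Q_i(I)$ by a function of $\varphi(\alpha_i\chi)$. Hence $\mathcal W(I)$ is also the commutant of the $\widehat Q_i$ in $\mathcal M(I)$.

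**Lemma 5.2.** *Let $a\in\mathcal W(I)$, with $I$ a line interval. Then $\omega(\beta_\gamma a)=\omega(a)$ along any path of Möbius maps $\gamma$ that starts at the identity and keeps $\gamma I$ a line interval.*

*Proof.* We work in the coordinate $y$. It suffices to differentiate along $\gamma_s(y)=y/(1-sy)$. The vacuum is invariant under the usual Möbius action on currents, and $\log\gamma_s'=2sy+O(s^2)$. So we must show that the normal functionals
$$\delta_i(a)=\tfrac d{ds}\Big|_{s=0}\omega\big(a\text{ shifted by }\varphi^\infty\mapsto\varphi^\infty+s\alpha_iy\big)$$
vanish on $\mathcal W(I)$.

Let $\Omega'$ be a coherent vector in which $\varphi^\infty$ is shifted on $I$ by $-b\alpha_i\int\chi(y')\log|y-y'|\,dy'$. It lies in the domain of $\widehat Q_i$. The normal functional
$$\Lambda(a)=\langle\widehat Q_i\Omega',a\Omega'\rangle-\langle a^*\Omega',\widehat Q_i\Omega'\rangle$$
vanishes on $\mathcal W(I)$.

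Take $a=e^{i\varphi^\infty(h)}$ with $\int h=0$. The shift cancels the contractions with $\chi$, and Wick's theorem gives
$$\Lambda(a)=C\,\omega(a)\int_I\big(E(y-i0)-E(y+i0)\big)\,dy,\qquad E(y)=\exp\Big(-ib\int(\alpha_i,h(y'))\log(y-y')\,dy'\Big),$$
with $C\ne0$ independent of $h$. The function $E$ is holomorphic outside $I$. Its residue at infinity shows that the integral equals $-2\pi b\int(\alpha_i,h(y))\,y\,dy$. Thus $\Lambda$ is a nonzero multiple of $\delta_i$ on Weyl operators, and hence on all of $\mathcal M(I)$. ∎

Let $\mathcal H_0\subset\mathcal F_0$ be the closed span of the $\pi_\infty(\mathcal W(I))\Omega$.

**Theorem 5.3.** *The restriction of $\pi_\infty$ to $\mathcal W$ on $\mathcal H_0$ extends to a representation $\pi_0$ on the circle, in which $\mathcal W$ is an irreducible conformal net with vacuum $\Omega$.*

*Proof.* Translations have a positive generator, and dilations form the modular group of $\mathcal M$ on a half-line. The usual analyticity argument shows that every $\mathcal W(I)\Omega$ is dense in $\mathcal H_0$. By Lemma 5.2, the formula $U(\gamma)a\Omega=\beta_\gamma(a)\Omega$ for $\gamma$ near the identity defines a positive energy representation of the universal cover of the Möbius group. Define $\pi_0$ on all intervals by covariance.

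The rotation by $-\pi$ carries the algebra of the half-line $(0,\pi)$ to that of $(-\pi,0)$. By Takesaki's theorem, both have as modular conjugation the restriction of the reflection $\varphi(x)\mapsto\varphi(-x)$. This reflection therefore commutes with that rotation. It also inverts rotations, so the rotation by $2\pi$ is trivial and $\pi_0$ descends to $S^1$. Locality and uniqueness of the vacuum are inherited from $\mathcal M$. ∎

Consequently $\mathcal W$ is a net of type III factors satisfying Haag duality, additivity and the Bisognano–Wichmann property [BGL, FJ].

### 5.2 Recovering the free field

For $a\in\mathcal M(c,c')$, define
$$\sigma^+_z(a)=\Phi a\Phi^*,\qquad\Phi=\Phi\big(Q(z,c),Q(c,c')\big),\qquad z<c,$$
$$\sigma^-_z(a)=\Psi^*a\Psi,\qquad\Psi=\Psi\big(Q(c,c'),Q(c',z)\big),\qquad c'<z .$$
Since $a$ commutes with $Q(z,c)$, Proposition 3.1 gives $\sigma_z^+(a)\in\mathcal W(z,c')$. Likewise $\sigma_z^-(a)\in\mathcal W(c,z)$. Both maps are the identity on $\mathcal W(c,c')$, and both are covariant under diffeomorphisms.

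They are also compatible with enlarging $(c,c')$. For $\sigma^+$ this follows from
$$\Phi(L,X+Y)=\Phi(L,X)\,\Phi(L,Y)=\Phi(L+X,Y)\,\Phi(L,X),$$
and $\sigma^-$ is symmetric.

**Proposition 5.4.** *We have $\mathcal H_0=\mathcal F_0$ and $\pi_0\sigma^+_{-\pi}=\pi_0\sigma^-_{\pi}=\pi_\infty$. Hence $\pi_z:=\pi_0\sigma_z^+=\pi_0\sigma^-_{z+2\pi}$ is a rotated copy of $\pi_\infty$, defined on $S^1\setminus\{z\}$.*

*Proof.* Let $\sigma$ be $\sigma^+_{-\pi}$ or $\sigma^-_\pi$. The state $\omega'=\langle\Omega,\pi_0\sigma(\cdot)\Omega\rangle$ is locally normal and invariant under affine maps of the line. By Lemma 4.1 and weak compactness of unit balls, $\|(\omega'-\omega)|_{\mathcal M(I)}\|\to0$ as $I$ shrinks to a point. This norm does not depend on $I$, so $\omega'=\omega$.

Thus $\pi_\infty(a)\Omega\mapsto\pi_0\sigma(a)\Omega$ defines an isometry from $\mathcal F_0$ into $\mathcal H_0$. It is the identity on $\mathcal H_0$, since $\sigma$ fixes $\mathcal W$. This forces $\mathcal H_0=\mathcal F_0$ and $\pi_0\sigma=\pi_\infty$. ∎

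### 5.3 Comparison with the vertex algebra

The next result justifies the name of the net. It is not needed in the later proofs.

**Proposition 5.5.** *For a line interval $I$, the algebra $\pi_0(\mathcal W(I))$ is generated by the closures of the smeared currents $Y(h)$, with $Y\in W_b(\mathfrak g)$ and $h\in C_c^\infty(I)$.*

*Proof.* Closures of smeared Wick polynomials are affiliated with $\mathcal M(I)$ [CKLW]. The kernel of the $i$-th screening is generated by the stress tensor $T_i$ of the $\alpha_i$-component of $\varphi$ and by the currents orthogonal to $\alpha_i$ [FF].

The unitary $g_i(t\widehat Q_i)$ commutes with these fields inside $I$. For $T_i$ this is the covariance of Theorem 4.3 in rank one. Average the unitary over small translations. The result preserves the smooth vectors of the translation generator, which form an invariant core for all Wick polynomials. It commutes with the same fields on a slightly smaller interval, and hence with their normally ordered products. Removing the average shows that $\overline{Y(h)}$ is affiliated with $\mathcal W(I)$.

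These closures generate a Möbius covariant subnet. By Takesaki's theorem it remains to show that $\Omega$ is cyclic for it. An irreducible Möbius summand of $\mathcal H_0$ of lowest weight $d\ge1$ has the form $L^2(\mathbb R_+,p^{2d-1}dp)$, and is spanned by the vectors $\psi(h)=\hat h$. For $h$ supported in $I$, the vector $\psi(h)$ lies in the domain of the Tomita operator of $\mathcal W(I)$ [FJ], and hence in that of $\mathcal M(I)$.

Now decompose $\mathcal F_0$ under the usual Möbius action of the current net, which has the same translations and dilations. The component of $\psi(h)$ in a summand of weight $d'$ is a constant times $p^{d-d'}\hat h(p)$. By the Bisognano–Wichmann property for $\mathcal M(I)$, this component is the Fourier transform of a distribution supported in $\bar I$. So it vanishes unless $d'\le d$. Therefore $\psi(h)=Y(h)\Omega$ for a Wick polynomial $Y$.

It follows that $\langle a^*\Omega,Y(h)\Omega\rangle=\langle Y(h)^*\Omega,a\Omega\rangle$ for every $a\in\mathcal W(I)'$. Take $a=u\,g_i(t\widehat Q_i)$, with $u$ a Weyl operator localized far to the right, and differentiate at $t=0$. The commutator of $\widehat Q_i$ with $Y$ is given by the $i$-th screening of $Y$, which has the form $:\!P(J,J',\dots)\,e^{b(\alpha_i,\varphi)}\!:$. We obtain that $P$ vanishes on the jets of the shift produced by $u$. As $u$ varies, these jets are Zariski dense. Hence $P=0$, and $Y\in W_b(\mathfrak g)$. ∎

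## 6 The braided tensor functor

### 6.1 Connes fusion

We recall the standard description of $\operatorname{Rep}\mathcal W$; see [Wa, Gu]. A representation on $\mathcal H_0\otimes V$ is *localized* in $I$ if it equals $\pi_0\otimes1$ on the complementary interval $I'$. Every separable representation is equivalent to one of this form.

By Haag duality, such a representation restricts to homomorphisms $\rho:\mathcal W(D)\to\mathcal W(D)\otimes B(V)$ for $D\supset I$. Intertwiners between two of them lie in $\mathcal W(I)\otimes B(V,V')$. Fusion is the composition $(\rho_1\otimes\mathrm{id})\circ\rho_2$, and on morphisms it is $T_1\boxtimes T_2=T_1\rho_1(T_2)$. The braiding is the unique natural family that equals the flip when $\rho_1$ is localized to the left of $\rho_2$. By additivity, all these data are determined by line intervals.

### 6.2 Frames

Let $V\in\mathbf{Pos}$. We write $\theta$ for $\theta\otimes\mathrm{id}$, and $S(I)$ for $S_V[Q(I)]$. By Lemma 2.4, $S(I)$ lies in $\langle Q(I)\rangle\otimes B(V)$, so it commutes with $\mathcal W(I)$.

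**Definition 6.1.** A unitary $s\in\mathcal A(I)\otimes B(V)$ is *charged* if $\theta_v(s)=e^{-i(v,H)}s$ for all $v$. A *frame* for $V$ on $I$ is a charged unitary such that
$$s\,Q(I)\,s^*=K^{-1}Q(I)+f .$$

By the commutation relations in Section 4.1, a charged unitary acts on $\mathcal A(D)$ as $\theta_{-\pi H}$ when $D<I$, and as $\theta_{\pi H}$ when $D>I$. In particular,
$$sQ(D)s^*=K^{-1}Q(D)\quad(D<I),\qquad sQ(D)s^*=KQ(D)\quad(D>I).\tag{6.1}$$

Enlarge $I$ to $\tilde I$ by adjacent intervals $I_-<I<I_+$. By (3.2) and (6.1),
$$s_{\tilde I}=S(I_+)^*s$$
is a frame on $\tilde I$. We call it the *extension* of $s$.

**Lemma 6.2.** *Let $V=\mathcal P_\lambda$, and split $I$ at a point into $I_1<I_2$. There is a charged unitary $m\in\mathcal A(I)\otimes B(V)$ with*
$$mQ(I_1)m^*=f^L,\qquad mQ(I_2)m^*=f^R .$$
*The unitary $s=S^L(I)^*m$ is a frame.*

*Proof.* For blocks $X<Y$, the neutral unitary $\Xi(X,Y)=\Psi(X,Y)\Phi(X,Y)$ carries $X$ to $Y$. Let $D_1$ be the left half of $I_1$ and $D_2$ the right half of $I_2$. Let $\chi$ be a density supported between them.

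Conjugate the pair $(Q(I_1),Q(I_2))$ in three steps.

1. The unitary $\Psi\big(Q(I_2\setminus D_2),Q(D_2)\big)\,\Phi\big(Q(D_1),Q(I_1\setminus D_1)\big)^*$ carries it to $(Q(D_1),Q(D_2))$.
2. The charged unitary $e^{-i\varphi(H\chi)}$ carries this to $(K^{-1}Q(D_1),KQ(D_2))$.
3. Since $K^{-1}Q(D_1)<f^L<f^R<KQ(D_2)$, the unitary $\Xi(f^R,KQ(D_2))^*\,\Xi(K^{-1}Q(D_1),f^L)$ carries this to $(f^L,f^R)$.

The first and third unitaries commute with $\mathbf p+H$, so the product $m$ is charged. The last assertion follows from (3.4) and Proposition 3.1. ∎

**Lemma 6.3.** *If $s_1,s_2$ are frames on $I$ for $V_1,V_2$, then $s_2s_1$ is a frame for $V_1\otimes V_2$. This product commutes with extension. In particular, every object has frames on every interval.*

*Proof.* The product is charged, and it conjugates $Q(I)$ to
$$(K^{(1)})^{-1}\big((K^{(2)})^{-1}Q(I)+f^{(2)}\big)+f^{(1)},$$
as required. By (3.3) and (6.1),
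$$S_{V_1\otimes V_2}(I_+)^*s_2s_1=S_{V_2}(I_+)^*\,s_2\,S_{V_1}(I_+)^*\,s_1 .\qquad∎$$

### 6.3 Construction of the functor

Let $s$ be a frame on a line interval $I$. For $\tilde I\supset I$ and $a\in\mathcal W(\tilde I)$, put
$$\rho_s(a)=s_{\tilde I}^*\,a\,s_{\tilde I}.$$
The element $a$ commutes with $K^{-1}Q(\tilde I)+f$ and with $H$. So $\rho_s(a)$ is $\theta$-invariant and commutes with $Q(\tilde I)$. That is, $\rho_s(a)\in\mathcal W(\tilde I)\otimes B(V)$. These maps are compatible with enlarging $\tilde I$, and they are trivial on intervals disjoint from $I$.

Let $t:V\to V'$ be a morphism, and let $s,s'$ be frames extended to a common interval $\tilde I$. The same reasoning shows that
$$\Pi(t)=s'^*\,t\,s\in\mathcal W(\tilde I)\otimes B(V,V').\tag{6.2}$$
This operator does not depend on $\tilde I$, and it intertwines $\rho_s$ with $\rho_{s'}$. Taking $t=1$ shows that all frames of $V$ give equivalent results.

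For an arbitrary interval $D\subset S^1$, choose a frame $s_1$ on a line interval disjoint from $D$. Represent $a\in\mathcal W(D)$ by $\pi_0(s^*s_1)\,\pi_0(a)\,\pi_0(s^*s_1)^*$.

This does not depend on $s_1$. Indeed, let $s_2$ be another choice. Either $s_1^*s_2$ is localized in $D'$, or $D$ is a line interval lying between the two frames. In the second case $\rho_{s_1}$ and $\rho_{s_2}$ are both trivial on $\mathcal W(D)$. In both cases $\pi_0(s_1^*s_2)$ commutes with $\pi_0(\mathcal W(D))$.

We obtain a representation $\Pi(V)$ of $\mathcal W$ on $\mathcal H_0\otimes V$, localized in $I$.

**Theorem 6.4.** *The functor $\Pi$ is a fully faithful unitary tensor functor. The operator $\mathrm{flip}\circ\mathcal R$ is a morphism in $\mathbf{Pos}$, and $\Pi$ sends it to the braiding.*

*Proof.* *Tensor structure.* By Lemma 6.3, $\rho_{s_2s_1}=(\rho_{s_1}\otimes\mathrm{id})\rho_{s_2}$. On morphisms,
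$$\Pi(t_1)\,\rho_{s_1}(\Pi(t_2))=(s_2's_1')^*(t_1\otimes t_2)\,s_2s_1=\Pi(t_1\otimes t_2).$$
So $\Pi$ is a strict tensor $*$-functor on the category of objects equipped with frames, which is equivalent to $\mathbf{Pos}$. It is clearly faithful.

*Fullness.* Let $T$ intertwine $\Pi(V)$ and $\Pi(V')$, defined by frames $s,s'$ on $I=(c,c')$. Put $t=s'Ts^*$. This operator is unchanged if we change the frames on $I$ and transport $T$ accordingly. We may use frames on $(c'-\epsilon,c')$, and then Haag duality gives $t\in\mathcal A(c'-\epsilon,c')\otimes B(V,V')$. By Lemma 4.1, $t\in B(V,V')$.

The relation $\theta_v(t)=e^{-i(v,H')}te^{i(v,H)}$ shows that $t$ intertwines $H$. It also intertwines $K^{-1}Q(I)+f$, and hence $f$, by (A.2).

Apply the same argument to the frames extended by $I_+$. It shows that $S_{V'}(I_+)^*\,t\,S_V(I_+)$ lies in $B(V,V')$, so it is fixed by $\theta_v$. Letting all $(v,\alpha_i)\to-\infty$ shows that it equals $t$. Thus $t$ intertwines $\prod_kg_{i_k}(e_{i_k}\otimes x_k)$, where the $x_k$ are coordinates of $Q(I_+)$.

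The commutator form of two consecutive blocks is nondegenerate, by Section 3.1. So the $x_k$ can be rescaled independently by unitaries on $\mathcal H$. Sending all but one of them to zero shows that $t$ intertwines each $e_i$. Hence $t$ is a morphism and $T=\Pi(t)$.

*Braiding.* Let $I_1<I_2$ be adjacent. Take a frame $s_1^\circ$ for $V_1$ on $I_1$, and a frame $s_2$ for $V_2$ on $I_2$. The extension of the first is $s_1=S^*s_1^\circ$, where $S=S_{V_1}[Q(I_2)]$. Put $\mathcal K=e^{-\pi i(H^{(1)},H^{(2)})}$. Then
$$s_1^\circ s_2s_1^{\circ*}=\theta_{\pi H^{(1)}}(s_2)=\mathcal Ks_2,\qquad s_2Ss_2^*=S_{V_1}[(K^{(2)})^{-1}Q(I_2)]\;S_{V_1}[f^{(2)}].$$
Since $\mathcal Ke_i^{(1)}\mathcal K^*=e_i^{(1)}K_i^{(2)}$, we obtain
$$s_1s_2s_1^*s_2^*=S^*\,\mathcal K\,S_{V_1}[(K^{(2)})^{-1}Q(I_2)]\,S_{V_1}[f^{(2)}]=\mathcal K\,S_{V_1}[f^{(2)}]=\mathcal R .$$
For these frames the braiding is the flip. By (6.2) and fullness, it is the image of $\mathrm{flip}\circ\mathcal R$. Naturality gives the same conclusion for all frames. ∎

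## 7 Positive representations as Fock modules

### 7.1 Identification of the image

**Theorem 7.1.** *For every $\lambda\in\mathfrak h$, we have $\Pi(\mathcal P_\lambda)\simeq\mathcal F_\lambda$.*

*Proof.* Put $V=\mathcal P_\lambda$. Take $m$ and $s$ from Lemma 6.2, on a short line interval $I$ split at $z$ into $I_1<I_2$.

*Step 1. A free field on intervals containing $I$.* Let $\tilde I=I_-\cup I\cup I_+$ be any interval, not necessarily in the line. By (3.4) and (6.1),
$$m_{\tilde I}:=S^L(\tilde I)\,s_{\tilde I}=S^L(I_-)\,S^R(I_+)^*\,m=m\,\Psi\big(Q(I_-),Q(I_1)\big)\,\Phi\big(Q(I_2),Q(I_+)\big)^*.\tag{7.1}$$
This unitary is charged and carries $Q(\tilde I)$ to $f$. Every $a\in\mathcal M(\tilde I)$ commutes with $f$ and $H$. Therefore
$$\sigma(a):=m_{\tilde I}^*\,a\,m_{\tilde I}\in\mathcal W(\tilde I)\otimes B(V).$$

The three expressions in (7.1) give three properties of $\sigma$.

- By the first, $\sigma=\rho_s$ on $\mathcal W(\tilde I)$.
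- By the second, $\sigma$ is compatible with enlarging $\tilde I$.
- By the third, $\sigma=\sigma_z^+\otimes1$ on $\mathcal M(I_+)$ and $\sigma=\sigma_z^-\otimes1$ on $\mathcal M(I_-)$.

*Step 2. Closing the circle.* Suppose that an interval $D\subset S^1$ lies, together with $I$, in a proper interval of $S^1$. Lift that interval to $\mathbb R$, and represent $\mathcal M(D)$ by $\pi_0\sigma$. Two different lifts are possible only when $D$ is disjoint from $I$. In that case both give $\pi_z\otimes1$, by Proposition 5.4.

Any two short intervals lie with $I$ in a proper interval, so all Weyl relations hold. A partition of unity therefore gives a representation $\Sigma$ of the current algebra of the circle on $\mathcal H_0\otimes V$. It is normal on every interval disjoint from $I$.

Replacing $(I,m)$ by another choice $(I^\sharp,m^\sharp)$ conjugates $\Sigma$ by $\pi_0(m_{\tilde I}^*m^\sharp_{\tilde I})$. So $\Sigma$ is normal on every interval. By Step 1 and additivity, it restricts to $\Pi(V)$ on $\mathcal W$.

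*Step 3. Irreducibility.* Let $T$ commute with $\Sigma$. Then $T$ commutes with $\pi_z(\mathcal M(I'))\otimes1$. By Haag duality and strong additivity of the current net, the commutant of $\pi_z(\mathcal M(I'))$ is generated by the $\pi_z(\mathcal M(D))$, with $D$ relatively compact in $I_1$ or in $I_2$. By the definition of $\sigma^\pm_z$, these algebras lie in $\pi_0(\mathcal W(I_1))$ or $\pi_0(\mathcal W(I_2))$. Hence
$$T\in(\mathcal W(I_1)\vee\mathcal W(I_2))\otimes B(V).$$

So $T$ commutes with $Q(I_1)$ and $Q(I_2)$. Then $mTm^*$ commutes with $f^L$ and $f^R$, which generate $B(V)$. It also commutes with $\mathbf p+H$, so it lies in $\mathcal M(I)$. Finally it commutes with $\mathcal M(I)$, because $T$ commutes with $m^*\mathcal M(I)m$. Thus $T$ is a scalar, and $\Sigma\simeq\mathcal F_{p(\lambda)}$ for some $p(\lambda)\in\mathfrak h$.

*Step 4. The momentum.* Let $h$ be supported in a line interval $\tilde I$ and equal to $1$ near $\bar I$. Put $a=e^{iJ(\mu h)}$, so that
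$$e^{2\pi i(\mu,p(\lambda))}=\Sigma(a)\,\Sigma\big(e^{iJ(\mu(1-h))}\big).$$
The last factor is given by $\pi_z$, and does not depend on $\lambda$.

The operator $a$ acts on $\mathcal A(I)$ as $\theta_{2\pi\mu}$, and $m$ is charged. Using $H=H^0-\lambda$, we get
$$m^*am=m^*e^{-2\pi i(\mu,H)}m\,a=e^{2\pi i(\mu,\lambda)}\,e^{-2\pi i(\mu,m^*H^0m)}\,a .$$
Here $m^*H^0m$ is the operator $H^0$ formed from the coordinates of $Q(I_1)<Q(I_2)$, which does not depend on $\lambda$. Neither do $\Phi$ and $\Psi$ in (7.1). Therefore $p(\lambda)=\lambda+p_0$ for a constant $p_0$.

Since $\mathcal P_\lambda\simeq\mathcal P_{w\lambda}$, the modules $\mathcal F_{\lambda+p_0}$ and $\mathcal F_{w\lambda+p_0}$ are equivalent over $\mathcal W$. The net contains the local diffeomorphisms, so their lowest weights agree. Thus $|\lambda+p_0|=|w\lambda+p_0|$ for all $\lambda$ and $w$, which gives $p_0=0$. ∎

Theorems 6.4 and 7.1 together prove Theorem 1.1.

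### 7.2 Fusion rules

The frames of Lemma 6.2 are decomposable in $\lambda$, so $\Pi$ commutes with direct integrals. Any direct integral decomposition of $\mathcal P_\lambda\otimes\mathcal P_\mu$ into positive representations therefore carries over to $\mathcal F_\lambda\boxtimes\mathcal F_\mu$.

In type $A$, Schrader and Shapiro [SS1, SS2] proved that
$$\mathcal P_\lambda\otimes\mathcal P_\mu\simeq\int^\oplus\mathcal P_\nu\otimes M^\nu_{\lambda\mu}\,dm(\nu).$$
Here $dm$ is the Sklyanin measure on the Weyl chamber, and $M^\nu_{\lambda\mu}$ is the Hilbert space quantizing $PGL_n$-local systems on the three-punctured sphere.

**Corollary 7.2.** *For $\mathfrak g=\mathfrak{sl}_n$,*
$$\mathcal F_\lambda\boxtimes\mathcal F_\mu\simeq\int^\oplus\mathcal F_\nu\otimes M^\nu_{\lambda\mu}\,dm(\nu).$$

## Appendix A. Quantum dilogarithm identities

Let $g=g_b$ be the non-compact quantum dilogarithm, normalized as in [Ip, Appendix A]. The statements below also hold with $b$ replaced by $b_i$.

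The function $g$ has modulus one on $\mathbb R_+$. It is bounded and holomorphic in the sector $0\le\arg x\le2\pi b^2$, and it satisfies $g(q^2x)=g(x)/(1+qx)$. With $\kappa=i/(2\sin\pi b^2)$,
$$|g(x)-1|\le Cx,\qquad|g(x)-1-\kappa x|\le Cx^2\qquad(x\ge0).\tag{A.1}$$

Let $x,y$ be positive, with $x^{is}y^{it}=e^{-2\pi ib^2st}y^{it}x^{is}$. Since $2\pi b^2<\pi$, Woronowicz's results [Wo] give
$$x+y=g(y/x)\,x\,g(y/x)^*=g(x/y)^*\,y\,g(x/y),\qquad g(x+y)=g(x)g(y).\tag{A.2}$$

Continuing the Weyl relations analytically through the sector gives, on the domains of $x$ and $y$ respectively,
$$x\,g(y)=(1+qy)^{-1}g(y)\,x,\qquad y\,g(x)^*=(1+q^{-1}x)^{-1}g(x)^*\,y.\tag{A.3}$$
The factors $(1+qy)^{-1}$ and $(1+q^{-1}x)^{-1}$ have norm at most $1$.
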